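# Binary Space Partitions for Disjoint Simplices in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1990, Paterson and Yao showed that $n$ disjoint simplices in $\mathbb R^d$, $d\ge3$, have a binary space partition (BSP) of size $O(n^{d-1})$, and that this is optimal for $d=3$. To our knowledge, no lower bound beyond $\Omega(n^2)$ has been found since, in any dimension.

We prove that size $\Omega(n^m)$ is necessary whenever $d\ge m(m+1)/2$. We also prove that size $O(n^{\beta+\varepsilon}\Delta^\varepsilon)$ suffices, where $\Delta$ is the spread of the input and $\beta=\min\{\lceil d/2\rceil,\,O(\sqrt d\log^{3/2}d)\}$. For inputs of polynomial spread, the optimal exponent is therefore $\sqrt d$ up to a polylogarithmic factor. It is exactly $2$ in $\mathbb R^4$ and exactly $3$ in $\mathbb R^6$. The lower bound adapts the polynomial slab technique of Afshani and Cheng.

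## 1 Introduction

Given $n$ pairwise disjoint simplices in $\mathbb R^d$, how many hyperplane cuts are needed to take them apart? We cut space by a hyperplane, recurse independently on both sides, and stop when no open cell meets a simplex. The resulting tree is a *binary space partition*. BSPs were introduced for hidden surface removal [8], and they are a standard tool in ray shooting and solid modeling. See Tóth [14] for a survey.

Their worst-case size is understood in two and three dimensions. We give new lower and upper bounds in higher dimensions.

### 1.1 Background and Previous Results

For disjoint segments in the plane, Paterson and Yao [11] gave BSPs of size $O(n\log n)$. Tóth [13, 15] later showed that the right bound is $\Theta(n\log n/\log\log n)$. For $d\ge3$, Paterson and Yao proved the upper bound $O(n^{d-1})$. It is tight in $\mathbb R^3$, by a construction related to Chazelle's polyhedron [4]: two families of objects follow the two rulings of the surface $z=xy$, one slightly above it and one slightly below.

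More is known for axis-parallel objects [12]. For example, Dumitrescu, Mitchell and Sharir [5] obtained size $O(n^{d/k})$ for axis-parallel rectangles of codimension $k$. However, the lower bounds in these papers are subquadratic.

For general simplices and $d\ge4$, this leaves the exponent anywhere between $2$ and $d-1$. In particular, it leaves open whether a quadratic BSP exists in every fixed dimension.

### 1.2 Our Results

We show that it does not. For every fixed $d\ge3$, there are $n$ disjoint $(d-1)$-simplices in $\mathbb R^d$ for which every BSP has size

$$\Omega(n^m),\qquad m=\left\lfloor\frac{\sqrt{8d+1}-1}{2}\right\rfloor .$$

The *spread* of an input is its diameter divided by the smallest distance between two of its objects. Our construction has spread $n^{O(1)}$. Conversely, we show that every input of spread at most $\Delta$ has a BSP of size

$$O\big(n^{\beta(d)+\varepsilon}\Delta^\varepsilon\big),\qquad \beta(d)=\min\Big\{\lceil d/2\rceil,\ 10\sqrt d\,(1+\ln d)^{3/2}\Big\}.$$

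The exponents compare as follows.

| $d$ | 3 | 4 | 5 | 6 | 10 | large |
|---|---|---|---|---|---|---|
| Previous lower bound | 2 | 2 | 2 | 2 | 2 | 2 |
| Our lower bound | 2 | 2 | 2 | 3 | 4 | $\sqrt{2d}-O(1)$ |
| Our upper bound (polynomial spread) | 2 | 2 | 3 | 3 | 5 | $O(\sqrt d\log^{3/2}d)$ |
| Previous upper bound | 2 | 3 | 4 | 5 | 9 | $d-1$ |

We do not improve the upper bound for inputs of unrestricted spread.

### 1.3 Technical Contributions

Afshani and Cheng [2], building on [1], express the intersection of two flats as a multilinear equation and thicken its zero set into a slab. By slicing one variable at a time, they show that a polynomial that is small on a noticeable part of a box must have small coefficients. Hence distinct slabs overlap very little.

We apply this idea to the cuts of a BSP. Our objects lie near a variety on which every cut becomes a multilinear polynomial. Slicing then shows that a cut which follows one grid flat closely cannot follow a distant parallel one. A direct volume count is not enough, because a convex cell can meet the variety in many components. We therefore count the branching nodes of the tree along grid flats of increasing dimension.

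For the upper bound, we use the fact that the normal spaces of disjoint flats intersect nontrivially. If some flat has small codimension $k$, projecting along it gives exponent $k$. This resembles the classical bound on decision tree depth by certificate complexity [3]. If all codimensions are at least $k$, we obtain exponent $O((d/k)\log^3d)$, an analogue of the bound of [5] for arbitrary orientations. The main step is to show that either a few flats determine the shape of a cell, or the problem reduces to lower dimensions.

## 2 Preliminaries

### 2.1 Notations and Definitions

A BSP is a binary tree in which every node has an open convex *cell*. Each internal node has a hyperplane, its *cut*, that splits its cell into the cells of its children. It is a BSP *for* a set of closed simplices, each of dimension less than $d$, if no leaf cell meets a simplex. Its *size* is the number of leaves. Allowing one simplex per leaf changes the optimal size by at most a factor of two.

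Hidden constants depend only on the dimension and on $\varepsilon$, unless we say otherwise. A polynomial is *multilinear* if it has degree at most one in each variable. Cubes are axis-parallel, and the *radius* of a cube is half its side length. The *normal space* $F^\perp$ of a flat $F$ is the orthogonal complement of its direction space.

### 2.2 Geometric Lemmas

The following is the multilinear form of the slicing argument of [2]. We prove it in Appendix A.

**Lemma 1.** *Let $p$ be multilinear on $\mathbb R^k$, and let $\|p\|$ be the maximum of $|p|$ on $[0,L]^k$. Let $y$ be uniform in a subcube of side $r$, and let $0<\delta\le1/2$. Then $\Pr[\,|p(y)|<\delta^k\|p\|\,]\le4k\delta L/r$.*

We also use three standard facts. Write $Q=[0,1]^u$.

**(F1) John's theorem** [10]. There is $\kappa=\kappa(u)\in(0,1]$ such that every convex body $C\subset\mathbb R^u$ has an invertible affine map $A_C$ with $A_C^{-1}C\subseteq Q$ and $\operatorname{vol}(A_C^{-1}C)\ge\kappa$. We fix one such map for each $C$. Also, a convex body of width at least $w$ in every direction has volume $\Omega(w^u)$.

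**(F2) Approximation by samples** [16, 10]. Fix $\gamma>0$ and a family of semialgebraic sets of bounded description complexity. There is an $s$ such that every probability distribution can be replaced by the uniform distribution on a multiset of $s$ points, changing the probability of each set in the family by at most $\gamma$.

**(F3) Weak compactness.** The Borel probability measures on a compact metric space form a compact metrizable space. On it, the measure of a fixed closed set is upper semicontinuous, and the measure of a fixed open set is lower semicontinuous.

### 2.3 Algebra Preliminaries

Let $X$ be a random subspace of a finite-dimensional real vector space $V$, taking finitely many values. Its *density* in $V$ is

$$\sigma(X)=\max_{0\ne W\subseteq V}\frac{\mathbb E\dim(X\cap W)}{\dim W}.$$

The next lemma is a case of the tensor product theorem of Faltings and Wüstholz [6]. Appendix B gives a proof by the scaling method of [9, 7].

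**Lemma 2.** *Let $X_1\subseteq V_1$ and $X_2\subseteq V_2$ be random subspaces, not necessarily independent. Then $X_1\otimes V_2+V_1\otimes X_2$ has density at most $\sigma(X_1)+\sigma(X_2)$ in $V_1\otimes V_2$.*

We also use Wedderburn's theorem: a finite-dimensional real algebra with a faithful simple module is a matrix algebra $M_q(\mathbb D)$ over a division algebra $\mathbb D$.

## 3 A Linear Algebra Lemma

This section is needed only for the upper bound. Call a tuple $(X_1,\dots,X_t)$ of subspaces of $\mathbb R^u$ *rigid* if it spans $\mathbb R^u$ and every nonzero linear map $g$ with $gX_i\subseteq X_i$ for all $i$ is invertible. The *cost* of the tuple is $\sum_i\dim X_i$. Put

$$\varphi(u)=100\,u\,(1+\ln u)^3 .$$

**Lemma 3.** *Let $\mathcal X$ be a nonempty set of nonzero subspaces of $\mathbb R^u$, and let $\varepsilon>0$. At least one of the following holds.*

1. *Some rigid tuple of members of $\mathcal X$ has cost at most $\varphi(u)$.*
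2. *There are proper nonzero subspaces $W_1,\dots,W_s$ and numbers $a_i>0$ such that*
$$\sum_i a_i\varphi(\dim W_i)\le\varphi(u)+\varepsilon,\qquad \sum_i a_i\dim(X\cap W_i)\ge\dim X\quad\text{for all }X\in\mathcal X.$$

**Proof.** For $u=1$ the tuple $(\mathbb R)$ is rigid, so let $u\ge2$. For a finite $\mathcal Y\subseteq\mathcal X$, consider the following zero-sum game. One player picks a proper nonzero subspace $W$, the other picks $X\in\mathcal Y$, and the first receives

$$\frac{\dim(X\cap W)}{\varphi(\dim W)}-\frac{\dim X}{\varphi(u)}.$$

There are finitely many payoff vectors, so the minimax theorem applies.

Suppose the value is nonnegative for every $\mathcal Y$. The conditions "$\dim W=j$ and $\dim(X\cap W)\ge i$" are semialgebraic of bounded complexity. By (F2), there are $s=s(u,\varepsilon)$ subspaces with

$$\frac1s\sum_{i=1}^s\frac{\dim(X\cap W_i)}{\varphi(\dim W_i)}\ge\frac{\dim X}{\varphi(u)+\varepsilon}\qquad\text{for all }X\in\mathcal Y.$$

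For fixed $X$, this is a closed condition on $(W_1,\dots,W_s)$, which ranges over a compact space. So one choice works for all of $\mathcal X$. Taking $a_i=(\varphi(u)+\varepsilon)/(s\varphi(\dim W_i))$ gives alternative 2.

Otherwise some game has negative value. Let $X$ be random according to the second player's optimal strategy, and put $p=\mathbb E\dim X/u$ and $L=1+\ln u$. Every subspace $W$, of dimension $b$ say, then satisfies

$$\mathbb E\dim(X\cap W)\le pb-\frac{pb\ln(u/b)}{L},\tag{1}$$

where the last term is zero for $b=0$. Since $\dim(X^\perp\cap W^\perp)=u-b-\dim X+\dim(X\cap W)$, we also get

$$\mathbb E\dim(X^\perp\cap W^\perp)\le(1-p)(u-b)-\frac{pb\ln(u/b)}{L}.\tag{2}$$

We now choose members of $\mathcal Y$ one at a time. Let $\mathcal A$ be the algebra of linear maps that preserve all the members chosen so far.

*Elimination step.* We claim that if $T_1,T_2$ are linear spaces of maps with $T_1T_2=0$, then at cost at most $4uL^2$ we can achieve $\mathcal A\cap T_1=0$ or $\mathcal A\cap T_2=0$.

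Let $I$ be the sum of the images of the maps in $T_2$. Then $T_2\subseteq I\otimes\mathbb R^u$ and $T_1\subseteq\mathbb R^u\otimes I^\perp$. There are two cases.

- If $\dim I\le u/2$, take $T=T_2$. The maps in $I\otimes\mathbb R^u$ that preserve $X$ form the space $(X\cap I)\otimes\mathbb R^u+I\otimes X^\perp$. By (1) and (2), the densities of $X\cap I$ and $X^\perp$ are at most $p-p/(2L)$ and $1-p$.
- If $\dim I>u/2$, take $T=T_1$. The maps in $\mathbb R^u\otimes I^\perp$ that preserve $X$ form the space $X\otimes I^\perp+\mathbb R^u\otimes(X^\perp\cap I^\perp)$. For $b\ge u/2$ we have $b\ln(u/b)\ge(u-b)/2$. So the densities of $X$ and $X^\perp\cap I^\perp$ are at most $p$ and $1-p-p/(2L)$.

In both cases, Lemma 2 shows that the maps in $T$ preserving $X$ form a space of expected dimension at most $\big(1-\frac{\mathbb E\dim X}{2uL}\big)\dim T$. Hence for some $X\in\mathcal Y$ this space has dimension at most $\big(1-\frac{\dim X}{2uL}\big)\dim T$. We choose that $X$, replace $T$ by this space, and repeat. Initially $\dim T\le u^2$, so $T$ becomes zero at cost at most $2uL\ln(u^2)+u\le4uL^2$. This proves the claim.

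*Splitting a module.* We maintain a faithful $\mathcal A$-module $M$, initially $\mathbb R^u$. Given a submodule $M'$, let

$$T_1=\{g\in\mathcal A:gM'=0\},\qquad T_2=\{g\in\mathcal A:gM\subseteq M'\}.$$

Faithfulness gives $T_1T_2=0$. After one elimination step, the new algebra acts faithfully on $M'$ or on $M/M'$.

*One round.* From a composition series of $M$, pick submodules $M'\subset M''$ such that $S=M''/M'$ is simple, and both $M'$ and $M/M''$ have dimension at most $(\dim M)/2$. Let $\mathcal S\cong M_q(\mathbb D)$ be the image in $\operatorname{End}(S)$ of the algebra at the start of the round.

After at most two splittings, the algebra acts faithfully on $M'$, on $M/M''$, or on $S$. We replace $M$ by that module. In the first two cases $\dim M$ has halved, and the round ends.

In the third case, $\mathcal A$ now embeds in $\mathcal S$. If $q=1$, then $\mathcal A$ has no zero divisors, so its nonzero elements are invertible, and we stop. If $q\ge2$, take an idempotent $e\in\mathcal S$ of rank $\lfloor q/2\rfloor$. The spaces $\mathcal S(1-e)$ and $e\mathcal S$ have product zero, and each has dimension at least $(\dim\mathcal S)/3$. We apply an elimination step to their preimages in $\mathcal A$. Then $\dim\mathcal A\le\frac23\dim\mathcal S$, which is at most $2/3$ of the dimension of the algebra at the start of the round.

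Neither $\dim M$ nor $\dim\mathcal A$ ever increases, so we stop within $\log_2u+\log_{3/2}u^2+1\le7L$ rounds. The total cost is at most $7L\cdot3\cdot4uL^2\le\varphi(u)$. The chosen subspaces span $\mathbb R^u$, since otherwise a rank-one map would vanish on all of them. This gives alternative 1. ∎

## 4 Lower Bounds for Binary Space Partitions

Fix $m\ge2$ and $d\ge m(m+1)/2$. Let $N$ be a large integer, and put $D=[0,N+1]^m$.

### 4.1 A Reduction from Cuts to Multilinear Polynomials

Name the first $m(m+1)/2$ coordinates of $\mathbb R^d$ as $x_1,\dots,x_m$ and $z_{ij}$ for $i<j$. Given a BSP, define

$$V(x)=\big(x,\ (x_ix_j)_{i<j},\ \omega\big),\qquad x\in\mathbb R^m .$$

Here $\omega$ fills the remaining coordinates, if any, with generic constants in $(0,1)$. Composing the affine function of a cut with $V$ gives a nonzero multilinear polynomial, which we call the *test* of that node. A node *holds* a set $Z\subseteq\mathbb R^m$ if its cell contains $V(Z)$.

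**Observation 4.** *Suppose a node holds the cube of radius $r$ centered at $x$. Then its cell contains $V(x)+e$ for every vector $e$ supported on the $z$-coordinates with $\|e\|_1\le r^2$.*

**Proof.** Give $s\in\{-1,1\}^m$ the probability $2^{-m}\big(1+r^{-2}\sum_{i<j}e_{ij}s_is_j\big)$. Then $\mathbb E\,V(x+rs)=V(x)+e$, and the cell is convex. ∎

### 4.2 Construction of the Input

Starting from $r_0=1/N$, define for $0\le k<m$

$$\delta_k=r_kN^{-m-2},\qquad \rho_k=\delta_k^m/N,\qquad r_{k+1}=\rho_k\delta_k^mN^{-m-2},$$

and put $w=r_m^2/m$. All these numbers are at least $N^{-O(1)}$. Let $\Gamma_0=\{1,\dots,N\}$ and $\Gamma_{k+1}=\Gamma_k+\{0,\rho_k\}$.

For $1\le i\le m$ and $a\in\Gamma_m$, consider the polyhedron

$$x_i=a,\qquad z_{ij}\ge ax_j+w\quad(j>i),\qquad z_{ji}\le ax_j-w\quad(j<i).$$

The slacks of these $m-1$ inequalities, together with the $d-m$ coordinates that do not appear on a left-hand side, form an affine coordinate system on the hyperplane $x_i=a$. Let $G_i(a)$ be the $(d-1)$-simplex on which these $d-1$ quantities are nonnegative and have sum at most $d(N+1)^2$. The input consists of these $n=m2^mN$ simplices.

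Simplices with the same $i$ lie in distinct parallel hyperplanes. For $i<j$, the function $z_{ij}-x_ix_j$ is at least $w$ on $G_i(a)$ and at most $-w$ on $G_j(b)$. So the simplices are pairwise disjoint. All coordinates are bounded by $N^{O(1)}$, so the same two facts show that the spread is $N^{O(1)}$.

**Observation 5.** *In a BSP for this input, no leaf holds a cube of radius $r_m$ whose center $x\in D$ has a coordinate $x_i\in\Gamma_m$.*

**Proof.** In Observation 4, take $e_{ij}=w$ for $j>i$, take $e_{ji}=-w$ for $j<i$, and let the other entries be zero. Then $V(x)+e\in G_i(x_i)$. ∎

### 4.3 Counting the Nodes

Fix a BSP for the input. We may assume that it has at most $N^m$ internal nodes.

A *grid $k$-flat* is obtained by fixing $m-k$ coordinates of $\mathbb R^m$ at values in $\Gamma_k$. A node is *deep* on a grid $k$-flat $\Phi$ if it holds a cube of radius $r_k$ that lies in $D$ and is centered on $\Phi$. Ancestors of deep nodes are deep, so the deep nodes form a subtree. Let $b(\Phi)$ be the number of leaves of this subtree, and let $b_k$ be the sum of $b(\Phi)$ over all grid $k$-flats.

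The root is deep on every grid point, so $b_0\ge N^m$. The only grid $m$-flat is $\mathbb R^m$, so $b_m$ is at most the size of the BSP. It remains to compare consecutive terms.

**Lemma 6.** *For $0\le k<m$, we have $b_k=O(b_{k+1})$.*

**Proof.** Say that a node *branches* on a grid $(k+1)$-flat $\Psi$ if both its children are deep on $\Psi$. At most $b(\Psi)$ nodes branch on $\Psi$. We charge each pair $(\Phi,v)$ counted by $b_k$ to a pair $(\Psi,v')$ in which $v'$ branches on $\Psi$.

Write $\delta=\delta_k$ and $\rho=\rho_k$. Let $a$ be the vector of fixed coordinates of $\Phi$. We write $(y,\xi)$ for the point whose free coordinates are $y\in\mathbb R^k$ and whose other coordinates are $a+\rho\xi$. Let $Z$ be a cube witnessing that $v$ is deep.

*Avoiding the thin slabs.* Choose $y$ uniformly from the cube of side $r_k$ in $\Phi$ that is concentric with $Z$. By Lemma 1 and a union bound, with probability $1-O(N^m\delta N/r_k)=1-O(1/N)$ we have

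$$|h(y,\xi)|\ge\delta^m\max_{y'\in[0,N+1]^k}|h(y',\xi)|\tag{3}$$

for every test $h$ and every $\xi\in\{0,1\}^{m-k}$. Fix such a $y$. For $k=0$ there is nothing to choose.

Let $M_h$ be the maximum of $|h(y,\xi)|$ over these $\xi$. It is positive by (3), because $h$ is multilinear and nonzero. Multilinear interpolation and (3) give $|h|=O(M_h\delta^{-m})$ for $y'\in[0,N+1]^k$ and $\xi\in[-4,4]^{m-k}$. So on this box, the partial derivatives of $h$ in the original coordinates are $O(M_h\delta^{-m}/\rho)$. We conclude:

> $(*)$ For $\xi\in[-2,3]^{m-k}$, the cube of radius $r_{k+1}$ centered at $(y,\xi)$ lies in $Z$, and each test $h$ varies on it by $O(M_hN^{-m-2})$.

*Extended edges.* Keep $y$ fixed, and consider the edges of the cube $\{0,1\}^{m-k}$ in $\xi$-space. Parametrize the line through each edge by its varying coordinate. Each test is affine on each of these lines, so there are $O(N^m)$ isolated zeros in total. Choose $\tau\in[1,2]$ so that all of them are at distance at least $N^{-m-1}$ from both $-\tau$ and $1+\tau$.

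Extend each edge to the parameter range $[-\tau,1+\tau]$, and call the two new endpoints its *tips*. A test *hits* an edge if it has a zero on the extended edge. We need two properties.

- (a) If $h$ does not hit an edge, then its values at the two vertices of the edge are within a factor of $2$. Indeed, $h$ has no zero in $[-1,2]$.
- (b) If $|h|\ge2^{-m}M_h$ at a vertex of an edge, then $|h|=\Omega(M_hN^{-m-1})$ at both tips. Indeed, a tip is within distance $3$ of that vertex, and at distance at least $N^{-m-1}$ from any zero of $h$ on the line.

*Finding the branching node.* Walk down from $v$, following the point $(y,0)$, until we meet a test that hits some edge. By (a), every test $h$ that we pass satisfies $|h|\ge2^{-m}M_h$ at all vertices. If we reached a leaf, then by $(*)$ it would hold the cube of radius $r_{k+1}$ centered at $(y,0)$, contradicting Observation 5. So we stop at an internal node $v'$. Let $g$ be its test.

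Start at a vertex where $|g|=M_g$, and take a shortest path to a vertex of an edge hit by $g$. By (a), $|g|\ge2^{-m}M_g$ at the end of this path. Let $i$ be the direction of the hit edge. Let $\Psi$ be the flat through this edge whose free coordinates are $x_i$ and those of $\Phi$. Its fixed coordinates lie in $\Gamma_{k+1}$, so it is a grid $(k+1)$-flat.

The test $g$ has opposite signs at the two tips of this edge. Every test that we passed has the same sign at both tips as at $(y,0)$, since it has no zero on the union of the extended edges. By (b) and $(*)$, all these signs persist on the cubes of radius $r_{k+1}$ around the tips. These cubes lie in $Z$, so each child of $v'$ holds one of them. Thus $v'$ branches on $\Psi$.

*Bounding the multiplicity.* On $\Psi$, write $g=g_0(y')+(x_i-a_i)g_1(y')$, and take maximum norms over $y'\in[0,N+1]^k$. By (3), $\|g_0\|\le M_g\delta^{-m}$. Along the extended edge, $|g|$ falls from at least $2^{-m}M_g$ to zero within distance $3\rho$. Hence $\|g_1\|\ge2^{-m}M_g/(3\rho)$, and

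$$\|g_0\|=O(1/N)\,\|g_1\|.$$

The polynomial $g_1$ depends only on $(\Psi,v',i)$. Suppose another charge to the same triple has fixed value $a_i'$ and polynomial $g_0'$. Then $g_0-g_0'=(a_i-a_i')g_1$, so $|a_i-a_i'|=O(1/N)$. This leaves $O(1)$ choices for $a_i\in\Gamma_k$.

The other fixed coordinates of $\Phi$ are within $\rho$ of those of $\Psi$, so there are $O(1)$ choices for $\Phi$. Given $\Phi$, the node $v$ is the unique leaf of the deep subtree of $\Phi$ on the path from the root to $v'$. So each pair $(\Psi,v')$ is charged $O(1)$ times. ∎

Applying Lemma 6 for $k=0,\dots,m-1$ gives our first result.

**Theorem 7.** *Fix $m\ge2$ and $d\ge m(m+1)/2$. There are sets of $n$ pairwise disjoint $(d-1)$-simplices in $\mathbb R^d$, of spread $n^{O(1)}$, for which every BSP has size $\Omega(n^m)$.*

## 5 Upper Bounds for Binary Space Partitions

In this section we identify a node with the closure of its cell. When we apply a BSP inside a smaller convex region, we skip the cuts that miss the interior of the current cell.

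### 5.1 Cuttings for Flats

We first show that a suitable tuple of flats nearly determines a cell.

**Lemma 8.** *Let $(X_1,\dots,X_t)$ be a rigid tuple in $\mathbb R^u$, or a tuple of $u$ independent lines. There are open neighborhoods $O_i$ of $X_i$, among subspaces of the same dimension, with the following property. Fix flats $F_1,\dots,F_t$ and $0<v\le1$. Suppose some interior-disjoint convex bodies $C\subseteq Q$ have volumes in $(v/2,v]$ and satisfy*

$$F_i\cap C\ne\emptyset\quad\text{and}\quad(A_C^{-1}F_i)^\perp\in O_i\qquad\text{for all }i.\tag{4}$$

*Then there are $O(\log^u(2/v))$ of them, where the constant depends only on the tuple $(X_i)$.*

**Proof.** The $X_i$ span $\mathbb R^u$. So if the $O_i$ are small, then $|x|=O(\max_i|P_ix|)$ whenever each $P_i$ is the orthogonal projection onto a member of $O_i$. It follows that under (4), a point within distance $O(1)$ of every $A_C^{-1}F_i$ is within distance $O(1)$ of $Q$.

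Suppose the tuple is rigid. If the $O_i$ are small enough, then every invertible map $g$ that sends a member of $O_i$ onto a member of $O_i$, for each $i$, has bounded condition number. Otherwise we could shrink the neighborhoods and take a limit of the maps $g/\|g\|$. The limit would be a nonzero singular map preserving every $X_i$.

Now let $C$ and $C'$ satisfy (4). The transpose of the linear part of $A_C^{-1}A_{C'}$ is such a map $g$. The absolute value of its determinant is $\Theta(1)$, because the two volumes are comparable. Thus $A_C^{-1}C'$ has diameter $O(1)$ and volume $\Omega(1)$. It meets every $A_C^{-1}F_i$, so it lies within distance $O(1)$ of $Q$. There is room for only $O(1)$ such bodies.

Suppose instead that the $X_i$ are independent lines, so that the $F_i$ are hyperplanes. Let $w_i$ be the largest distance from a point of $C$ to $F_i$, rounded up to a power of two. Since $C\subseteq Q$, we have $\Omega(v)\le w_i\le O(1)$. The parallelotope $\{x:\operatorname{dist}(x,F_i)\le w_i\text{ for all }i\}$ contains $C$. By the first paragraph, its image under $A_C^{-1}$ has diameter $O(1)$, so its volume is $O(v)$. There are $O(\log^u(2/v))$ such parallelotopes, and each contains $O(1)$ of the bodies. ∎

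For a Borel measure $\mu$ on flats and a closed set $C$, put

$$\mu_r(C)=\int_{F\cap C\ne\emptyset}r^{\operatorname{codim}F}\,d\mu(F).$$

**Lemma 9.** *Let $\mu$ be a measure of total mass at most $1$ on the flats of $\mathbb R^u$. Let $r,H\ge1$ and $0<\varepsilon\le1$. There is a BSP of $Q$ with $O(r^{f+\varepsilon}H^\varepsilon)$ leaves in which every leaf $C$ satisfies $\mu_r(C)\le2$ or $\operatorname{vol}C\le1/H$. Here $f=\varphi(u)$ in general, and $f=u$ if all the flats are hyperplanes. The constant depends only on $u$ and $\varepsilon$.*

**Proof.** We prove both versions by induction on $u$. The flat $\mathbb R^u$ contributes at most $1$ to $\mu_r$, so we discard it and aim for $\mu_r(C)\le1$. Let $\mathcal F$ be the compact space of proper flats meeting $Q$, or of hyperplanes meeting $Q$ in the second version. We may assume that $\mu$ is a probability measure on $\mathcal F$.

For a probability measure $\nu$ on $\mathcal F$, define $\lambda_\nu(C)\in[1,\infty]$ as the solution of $\nu_\lambda(C)=1$, with value $\infty$ if almost no flat meets $C$. Define the *weight*

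$$\operatorname{wt}_\nu(C)=\lambda_\nu(C)^{-(f+\varepsilon)}(\operatorname{vol}C)^\varepsilon .$$

Call $\nu$ *easy* if the leaves of some BSP of $Q$ have total weight less than $\kappa/2$. By (F3), the same BSP then works on a neighborhood of $\nu$.

*Step 1: a dichotomy.* Let $\mathcal X$ be the set of normal spaces of the flats in the support of $\nu$. We claim that either $\nu$ is easy, or $\mathcal X$ contains a tuple as in Lemma 8 of cost at most $f$.

Suppose there is no such tuple. Then $u\ge2$, and there are proper subspaces $W_1,\dots,W_s$ and numbers $a_i>0$ with

$$\sum_ia_if_i\le f+\varepsilon/3,\qquad\sum_ia_i\dim(X\cap W_i)\ge\dim X\quad\text{for all }X\in\mathcal X,$$

where $f_i$ is the value of $f$ in dimension $\dim W_i$. In the general version this is Lemma 3. For hyperplanes, take $s=1$, $a_1=1$, and let $W_1$ be the span of $\mathcal X$.

Let $\pi_i$ be the orthogonal projection onto $W_i$, rescaled and translated so that it maps $Q$ into a unit cube. The flat $\pi_iF$ has codimension $\dim(F^\perp\cap W_i)$. Take $R$ large, and put $H'=R^{(f+\varepsilon)/\varepsilon}$.

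We partition $Q$ in $s$ stages, starting with the measure $\nu$. In stage $i$, we apply the induction hypothesis in each current cell to the image of its measure under $\pi_i$, scaled to mass one. We use the parameters $R^{a_i}$, $H'$ and a small $\varepsilon'$, and pull the cuts back through $\pi_i$. A new cell whose leaf has volume at most $1/H'$ is not cut further. In every other new cell, we keep the flats that meet it and multiply their measure by $R^{a_i\dim(F^\perp\cap W_i)}$. This at most doubles the mass.

For small enough $\varepsilon'$, there are $O(R^{f+2\varepsilon/3})$ final cells. Each has volume $O(1/H')$ or satisfies $\nu_R(C)\le2^s$. In the latter case $\lambda_\nu(C)\ge R/2^s$. So each has weight $O(R^{-f-\varepsilon})$. The constants here may depend on $\nu$, but not on $R$. The total weight tends to zero as $R$ grows, so $\nu$ is easy.

*Step 2: the tree.* By Step 1 and (F3), finitely many open sets cover all probability measures on $\mathcal F$, and each set is of one of two kinds.

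- An *easy set* has one BSP witnessing that all its members are easy.
- A *hard set* has a tuple of cost at most $f$, neighborhoods $O_i$ from Lemma 8, and a number $\theta>0$, such that all its members satisfy $\nu\{F:F^\perp\in O_i\}>\theta$ for every $i$.

This cover depends only on $u$ and $\varepsilon$.

Write $\lambda=\lambda_\mu$ and $\operatorname{wt}=\operatorname{wt}_\mu$. Starting from $Q$, we subdivide a cell $C$ as long as $\lambda(C)<r$ and $\operatorname{vol}C>1/H$. To do so, we restrict $\mu$ to the flats meeting $C$, multiply it by $\lambda(C)^{\operatorname{codim}F}$, and map it by $A_C^{-1}$. This gives a probability measure $\nu_C$ on $\mathcal F$.

If $\nu_C$ lies in an easy set, we apply the BSP of that set to $C$ through $A_C$. The child $C'$ that comes from a leaf $E$ satisfies

$$\lambda(C')\ge\lambda(C)\,\lambda_{\nu_C}(E),\qquad\operatorname{vol}C'\le\operatorname{vol}C\cdot\operatorname{vol}E/\kappa.$$

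So the $O(1)$ children have total weight at most $\operatorname{wt}(C)/2$. Otherwise we call $C$ *hard*, and cut it into two parts of equal volume. Each has weight at most $2^{-\varepsilon}\operatorname{wt}(C)$.

Every subdivided cell has weight at least $r^{-f-\varepsilon}H^{-\varepsilon}$, so the process ends. For the same reason, it suffices to show that the total weight $\Sigma$ of all cells is $O(1)$. Summing the bounds on the children gives

$$\Sigma\le1+\Sigma/2+2\sum_{C\text{ hard}}\operatorname{wt}(C).$$

*Step 3: the hard cells.* Fix a hard set and a number $v=2^{-j}$. Consider the hard cells with $\nu_C$ in that set and volume in $(v/2,v]$. They are interior-disjoint, because the descendants of a hard cell have at most half its volume.

Draw $F_1,\dots,F_t$ independently from $\mu$. Each such cell satisfies (4) with probability at least

$$\prod_i\theta\,\lambda(C)^{-\dim X_i}\ge\theta^t\lambda(C)^{-f}.$$

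By Lemma 8, these probabilities sum to $O(\log^u(2/v))$. So these cells have total weight $O(v^\varepsilon\log^u(2/v))$. The sum over all $j\ge0$ and all hard sets is $O(1)$. ∎

### 5.2 Using Disjointness

For a compact convex set $B$, define its *$K$-dilate* as $B^K=B+K(B-B)$. This operation is monotone under inclusion and commutes with affine maps. For a measure $\nu$ on convex sets, let $\nu[C]$ be the measure of those that meet $C$.

**Lemma 10.** *For every $u\ge1$ and $0<\varepsilon\le1$ there is a $K$ with the following property. Let $\nu$ be a probability measure on the nonempty compact convex subsets of $Q$. Suppose that the $K$-dilates of two independent samples intersect with probability at most $1/K$. Then $Q$ has a BSP with at most $K$ leaves $C$ such that*

$$\sum_C\nu[C]^{\beta(u)+\varepsilon}(\operatorname{vol}C)^\varepsilon<\kappa/2.\tag{5}$$

**Proof.** Suppose there is a counterexample $\nu_K$ for every integer $K$. The convex sets form a compact space in the Hausdorff metric, so a subsequence converges weakly to some $\nu$. By (F3), a BSP that satisfies (5) for $\nu$ also satisfies it far along the subsequence. So it suffices to find a BSP for $\nu$.

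Let $B^\perp$ be the normal space of the affine hull of $B$. We claim that $B^\perp\cap B'^\perp\ne0$ for all $B,B'$ in the support of $\nu$, including $B=B'$. Otherwise $(B-B)+(B'-B')$ contains a ball around the origin. A fixed smaller ball works for all nearby pairs, so their $K$-dilates intersect once $K$ is large. By (F3), the probability of these pairs stays bounded away from zero along the subsequence. This is a contradiction.

Choose $B_0$ in the support minimizing $k=\dim B_0^\perp$, so $k\ge1$. We can apply Lemma 9 to the affine hulls, with a small $\varepsilon'$, in three ways.

1. Project onto $B_0^\perp$. By the claim, every image lies in a hyperplane. The hyperplane version has exponent $k$.
2. Project onto any subspace of dimension $u-k+1$. It meets every $B^\perp$ nontrivially, so the hyperplane version has exponent $u-k+1$.
3. Use the general version with parameter $r^{1/k}$. All codimensions are at least $k$, so the exponent is $\varphi(u)/k$.

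We have $\min\{k,u-k+1\}\le\lceil u/2\rceil$ and $\min\{k,\varphi(u)/k\}\le\sqrt{\varphi(u)}$. So the best option gives $O(r^{\beta(u)+\varepsilon'}H^{\varepsilon'})$ leaves, each with $\nu[C]\le2/r$ or volume $O(1/H)$.

Take $H=r^{(\beta(u)+\varepsilon)/\varepsilon}$. Then every term in (5) is $O(r^{-\beta(u)-\varepsilon})$. For small enough $\varepsilon'$, the sum tends to zero as $r$ grows. ∎

### 5.3 Building the Partition

Fix $d$ and $0<\varepsilon\le1$, and put $\beta=\beta(d)$. Take $K\ge1$ large enough for Lemma 10 in all dimensions $u\le d$. Since $\beta(u)\le\beta$, inequality (5) also holds with $\beta$ in place of $\beta(u)$.

**Lemma 11.** *Let $0\le u\le d$ and $0<\eta\le1$. Consider $s\ge1$ colored compact convex sets in a cube of side $O(1)$ in $\mathbb R^u$, with at most $\ell$ sets of each color. Suppose that the $K$-dilates of differently colored sets are at distance at least $\eta$. Then there is a BSP with $O(s^{\beta+\varepsilon}\eta^{-u^2\varepsilon})$ leaves, each meeting at most $K\ell$ of the sets.*

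**Proof.** We use induction on $u$. For $u=0$ there is only one color, and there is nothing to do.

For $u\ge1$, first cut out the cube. Let $s_C$ be the number of sets meeting a cell $C$. We subdivide $C$ as long as $s_C>K\ell$ and its width exceeds $\eta/(4K+4)$ in every direction.

Clip the sets to such a cell. Two random clipped sets have the same color with probability less than $1/K$, and otherwise their dilates are disjoint. So Lemma 10 applies through $A_C$. It gives at most $K$ children, over which the potential $s_C^{\beta+\varepsilon}(\operatorname{vol}C)^\varepsilon$ sums to at most half of its value at $C$.

Hence the total potential of all cells is $O(s^{\beta+\varepsilon})$. By (F1), every subdivided cell has volume $\Omega(\eta^u)$. So the process ends, and its leaves satisfy

$$\sum_C(1+s_C)^{\beta+\varepsilon}=O(s^{\beta+\varepsilon}\eta^{-u\varepsilon}).$$

A leaf with $s_C>K\ell$ lies between two parallel hyperplanes at distance at most $\eta/(4K+4)$. Project its clipped sets orthogonally onto one of them. Every point of a dilate moves by at most $\eta/4$, so differently colored dilates remain at distance at least $\eta/2$. We apply the induction hypothesis in this hyperplane and pull back the cuts. Since $u+(u-1)^2\le u^2$, the bound follows. ∎

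Now take $n$ disjoint simplices of spread at most $\Delta$, where $\Delta\ge2$. Scale them so that their union has diameter $1$. Put $\zeta=1/(4dK\Delta)$. Cover $[0,1]$ by the interval $[0,\zeta]$ and $O(\log\Delta)$ intervals of the form $[t,(1+1/K)t]$. Prescribing an interval for each barycentric coordinate splits a simplex into at most $\ell=O(\log^d\Delta)$ convex pieces. We color each piece by its simplex.

On the $K$-dilate of a piece, all barycentric coordinates are at least $-K\zeta$. So the dilate lies within distance $dK\zeta=1/(4\Delta)$ of its simplex, and Lemma 11 applies with $\eta=1/(2\Delta)$.

Each resulting leaf meets at most $K\ell$ simplices. We finish it by cutting along one hyperplane containing each of them, which creates $O(\ell^d)$ leaves. The total size is $O(n^{\beta+\varepsilon}\Delta^{d^2\varepsilon}\log^{O(1)}\Delta)$. Rescaling $\varepsilon$ gives our second result.

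**Theorem 12.** *Fix $d$ and $\varepsilon>0$. Any $n$ pairwise disjoint simplices of dimension less than $d$ in $\mathbb R^d$, of spread at most $\Delta$ with $\Delta\ge2$, have a BSP of size $O(n^{\beta(d)+\varepsilon}\Delta^\varepsilon)$, where $\beta(d)=\min\{\lceil d/2\rceil,\,10\sqrt d\,(1+\ln d)^{3/2}\}$.*

## 6 Conclusion and Open Problems

We have shown that disjoint simplices can require cubic BSPs in $\mathbb R^6$, and that the exponent grows without bound with the dimension. For polynomial spread, the exponent lies between $\sqrt{2d}-O(1)$ and $O(\sqrt d\log^{3/2}d)$. In $\mathbb R^4$ and $\mathbb R^6$, our bounds for such inputs match up to a factor $n^\varepsilon$.

The main remaining problem is to remove the dependence on the spread from Theorem 12. The logarithmic factor in the exponent comes entirely from Lemma 3, and we do not know whether it is needed. The smallest dimension with a gap is $d=5$, where the exponent for polynomial spread lies between $2$ and $3$. Finally, our compactness arguments give no explicit constants, and an effective construction would be of interest.

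## References

1. P. Afshani and P. Cheng. Lower bounds for semialgebraic range searching and stabbing problems. *SoCG*, 2021.
2. P. Afshani and P. Cheng. Lower bounds for intersection reporting among flat objects. *SoCG*, 2023.
3. M. Blum and R. Impagliazzo. Generic oracles and oracle classes. *FOCS*, 1987.
4. B. Chazelle. Convex partitions of polyhedra: a lower bound and worst-case optimal algorithm. *SIAM J. Comput.* 13, 1984.
5. A. Dumitrescu, J. S. B. Mitchell and M. Sharir. Binary space partitions for axis-parallel segments, rectangles, and hyperrectangles. *Discrete Comput. Geom.* 31, 2004.
6. G. Faltings and G. Wüstholz. Diophantine approximations on projective spaces. *Invent. Math.* 116, 1994.
7. J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. *J. Comput. Syst. Sci.* 65, 2002.
8. H. Fuchs, Z. M. Kedem and B. F. Naylor. On visible surface generation by a priori tree structures. *SIGGRAPH*, 1980.
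9. G. Kempf and L. Ness. The length of vectors in representation spaces. *Lecture Notes in Math.* 732, 1979.
10. J. Matoušek. *Lectures on Discrete Geometry*. Springer, 2002.
11. M. S. Paterson and F. F. Yao. Efficient binary space partitions for hidden-surface removal and solid modeling. *Discrete Comput. Geom.* 5, 1990.
12. M. S. Paterson and F. F. Yao. Optimal binary space partitions for orthogonal objects. *J. Algorithms* 13, 1992.
13. C. D. Tóth. A note on binary plane partitions. *Discrete Comput. Geom.* 30, 2003.
14. C. D. Tóth. Binary space partitions: recent developments. In *Combinatorial and Computational Geometry*, MSRI Publications 52, 2005.
15. C. D. Tóth. Binary plane partitions for disjoint line segments. *Discrete Comput. Geom.* 45, 2011.
16. V. N. Vapnik and A. Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. *Theory Probab. Appl.* 16, 1971.

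## Appendix A: Proof of Lemma 1

Let $h$ be affine on $[0,L]$, with maximum absolute value $M$. If $|h|<\delta M$ somewhere on $[0,L]$, then the slope of $h$ is at least $M/(2L)$ in absolute value. So the set where $|h|<\delta M$ has length at most $4\delta L$.

Start at a point where $|p|=\|p\|$, and replace its coordinates by those of $y$, one at a time. Conditioned on the earlier coordinates, a replacement brings $|p|$ below $\delta$ times its previous value with probability at most $4\delta L/r$. A union bound finishes the proof. ∎

## Appendix B: Proof of Lemma 2

Let $X\subseteq V$ have density $\sigma$, and let $\sigma'>\sigma$. We first show that, for some inner product on $V$, the orthogonal projections satisfy $\mathbb EP_X\preceq\sigma'\,\mathrm{Id}$.

Put $v=\dim V$ and fix any inner product. Let $\nu$ be the law of $X$, plus the uniform measure on lines with total mass $\sigma'v-\mathbb E\dim X>0$. Then $\int\dim Y\,d\nu=\sigma'v$, while $\int\dim(Y\cap W)\,d\nu\le\sigma\dim W$ for every proper subspace $W$. For $g\in SL(V)$, let $J(g,Y)$ be the factor by which $g$ scales volume on $Y$, and put

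$$\Lambda(g)=\int\ln J(g,Y)\,d\nu(Y).$$

We claim that $\Lambda(g)\to\infty$ as $\|g\|\to\infty$. Take any sequence with $\|g\|\to\infty$. Let $s_1\ge\dots\ge s_v$ be the logarithms of the singular values, and put $T=s_1-s_v$, so that $T\to\infty$. Pass to a subsequence along which $s_i/T\to t_i$ and the right singular vectors converge to a basis $e_1,\dots,e_v$. Then $\sum t_i=0$ and $t_1>0$. Put $W_i=\operatorname{span}(e_{i+1},\dots,e_v)$.

For a subspace $Y$, let $S$ be the set of indices $i$ with $\dim(Y\cap W_{i-1})>\dim(Y\cap W_i)$. These are the pivot columns of $Y$ in the limiting basis, so the corresponding minor is nonzero. The Cauchy–Binet formula gives

$$\liminf\frac{\ln J(g,Y)}{T}\ge\sum_{i\in S}t_i=t_1\dim Y-\sum_{i<v}(t_i-t_{i+1})\dim(Y\cap W_i).$$

We have $\ln J/T\ge-v$ and $\sum_{i<v}(t_i-t_{i+1})\dim W_i=vt_1$. By Fatou's lemma, $\liminf\Lambda(g)/T\ge(\sigma'-\sigma)vt_1>0$. This proves the claim.

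Thus $\Lambda$ has a minimizer $g$. Differentiating at $g$ gives $\int\operatorname{tr}(ZP_{gY})\,d\nu=0$ for every traceless $Z$. Hence $\int P_{gY}\,d\nu=\sigma'\,\mathrm{Id}$, and the inner product $\langle gx,gy\rangle$ is the one we need.

Choose such inner products on $V_1$ and $V_2$, for numbers $\sigma_i'>\sigma(X_i)$. The projection onto $U=X_1\otimes V_2+V_1\otimes X_2$ satisfies

$$P_U\preceq P_{X_1}\otimes\mathrm{Id}+\mathrm{Id}\otimes P_{X_2}.$$

So for every subspace $W\subseteq V_1\otimes V_2$,

$$\mathbb E\dim(U\cap W)\le\mathbb E\operatorname{tr}(P_UP_W)\le(\sigma_1'+\sigma_2')\dim W .$$

Letting $\sigma_i'$ tend to $\sigma(X_i)$ proves the lemma. ∎
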